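\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\cw}{cw}
\DeclareMathOperator{\rw}{rw}

\title{Cliquewidth at most $k$ is NP-complete for fixed $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  Corneil, Habib, Lanlignel, Reed and Rotics showed that graphs of
  cliquewidth at most~3 can be recognized in polynomial time.
  Fellows, Rosamond, Rotics and Szeider showed that deciding whether a
  graph has cliquewidth at most $k$ is NP-complete when $k$ is part of
  the input, and left open the case of fixed $k$.  We prove that the
  problem is NP-complete for every fixed $k\geq 11000$.  So, unless
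  P${}={}$NP, cliquewidth cannot be computed in polynomial time on
  graphs of bounded rankwidth.  We also show, with no complexity
  assumption, that for these values of $k$ the graphs of cliquewidth
  at most $k$ are not definable in counting monadic second-order
  logic.
\end{abstract}

\section{Introduction}

The \emph{cliquewidth} $\cw(G)$ of a graph $G$ is the number of labels
needed to build $G$ with four simple operations.  It originates in the
work of Courcelle, Engelfriet and Rozenberg~\cite{CER}, see
also~\cite{CO}.  Given such a construction with a bounded number of
labels, every property expressible in monadic second-order logic can
be tested in linear time~\cite{CMR}.

Oum and Seymour~\cite{OS} introduced the \emph{rankwidth} $\rw(G)$ and
proved that $\rw(G)\leq \cw(G)\leq 2^{\rw(G)+1}-1$.  The two parameters
are thus bounded on the same classes, and they are often used
interchangeably.  This is the case in the survey~\cite{DJP}, and in
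the construction by Ho\`ang and Trotignon~\cite{HT} of split graphs and
rings of large width.  Our purpose is to show that they behave very
differently when one asks for their exact value.

For every fixed $k$, graphs of rankwidth at most $k$ can be recognized
in cubic time, and they are definable in counting monadic second-order
logic~\cite{COum}.  Graphs of treewidth at most $k$ can be recognized
in linear time~\cite{Bod}.  Much less is known for cliquewidth.
Corneil, Habib, Lanlignel, Reed and Rotics~\cite{CHLRR} gave a
polynomial time algorithm for $k\leq 3$.  Espelage, Gurski and
Wanke~\cite{EGW} gave one for every $k$ when the input has bounded
treewidth.  The result closest to ours is due to Fellows, Rosamond,
Rotics and Szeider~\cite{FRRS}: deciding whether $\cw(G)\leq k$ is
NP-complete when $k$ is part of the input.  In their reduction, $k$
grows with the instance.  Whether the problem is polynomial for every
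fixed $k$ is a long-standing question, see~\cite{CHLRR,FRRS,DJP}.  To
our knowledge, the complexity was not known for any $k\geq 4$.

Our main result is that the answer is negative unless P${}={}$NP.

\begin{theorem}
  \label{th:main}
  For every fixed integer $k\geq 11000$, deciding whether a graph has
  cliquewidth at most $k$ is NP-complete.  Moreover, it is NP-hard to
  distinguish graphs of cliquewidth at most $k$ from graphs of
  cliquewidth at least $k+\lfloor k/1000\rfloor-10$.
\end{theorem}

We did not try to optimize the constant, and we say nothing about
$4\leq k<11000$.  Two of our tools are classical.  One is to bound the
number of labels by counting neighborhoods, as in~\cite{GR}.  The other
is to encode a packing problem by jobs that must fit between fixed
obstacles~\cite{GJ}.  The main new ingredient is a gadget in which two
distant parts of a graph save labels only if they are added in the same
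union.

In Section~\ref{s:cw}, we define cliquewidth and prove two basic
lemmas.  In Section~\ref{s:gadgets}, we describe the gadgets, and in
Section~\ref{s:time} we assemble them into graphs called
\emph{timetables}.  Section~\ref{s:outline} explains how the proof
works.  The upper bound on the cliquewidth of timetables is proved in
Section~\ref{s:upper}, and the lower bound in Sections~\ref{s:trunk}
and~\ref{s:lower}.  Section~\ref{s:app} gives consequences for
rankwidth, approximation and logic, and Section~\ref{s:open} lists open
questions.

\section{Cliquewidth}
\label{s:cw}

A \emph{$k$-expression} builds a graph whose vertices have labels in
$\{1,\dots,k\}$, using the following operations:
\begin{itemize}
\item create a vertex with a given label;
\item take the disjoint union of two labeled graphs;
\item for $i\neq j$, \emph{join} $i$ and $j$, that is, add all edges
  between the vertices with label $i$ and the vertices with label $j$;
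\item for $i\neq j$, give label $j$ to all vertices with label $i$.
\end{itemize}
The cliquewidth of $G$ is the least $k$ such that some $k$-expression
builds $G$.

We denote a union of an expression by $(Y,X)$, where $Y$ and $X$ are
the vertex sets of the two graphs that it combines, in either order.
These two sets are its \emph{operands}.  The labels \emph{at} this
union are those that the vertices of $Y\cup X$ have when it is
performed.  Two disjoint sets are \emph{complete} to each other if all
edges between them are present.

Let $(Y,X)$ be a union of an expression for $G$, and let
$u,v\in Y\cup X$ be distinct.  A vertex $w$ of $G$ \emph{separates $u$
  from $v$} if $w$ is adjacent to $u$, is not adjacent to $v$, and does
not belong to the operand that contains $u$.  We allow $w=v$, and we
allow $w\notin Y\cup X$.

\begin{lemma}
  \label{l:sep}
  If $u$ and $v$ have the same label at the union $(Y,X)$, then they
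  have the same label at all later unions that involve them, and no
  vertex separates $u$ from $v$ at $(Y,X)$.
\end{lemma}

\begin{proof}
  No operation splits a set of vertices with the same label.  Let $w$
  be a neighbor of $u$ outside the operand that contains $u$.  The edge
  $uw$ is created by a join performed after $(Y,X)$.  At that moment,
  $v$ has the label of $u$ and $w$ has another label.  So $w\neq v$,
  and this join creates the edge $vw$.
\end{proof}

In particular, two vertices of an operand $S$ with different
neighborhoods outside $S$ have different labels at the union of which
$S$ is an operand.

Let $Y,X$ be disjoint subsets of $V(G)$.  A partition $\Pi$ of
$Y\cup X$ is \emph{valid} for $(Y,X)$ if the ends of every edge between
$Y$ and $X$ lie in two distinct classes of $\Pi$ that are complete to
each other.

\begin{lemma}
  \label{l:valid}
  Let $\Pi$ be valid for $(Y,X)$ and have at most $k$ classes.  Suppose
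  that each of $G[Y]$ and $G[X]$ has a $k$-expression in which any two
  vertices with the same final label lie in the same class of $\Pi$.
  Then $G[Y\cup X]$ has a $k$-expression whose final labels define the
  partition $\Pi$.
\end{lemma}

\begin{proof}
  Number the classes of $\Pi$.  In each of the two expressions, merge
  the labels that end in the same class.  Then permute the names of the
  labels throughout that expression, so that every vertex ends with the
  number of its class.  Take the union, and join every two classes that
  contain the ends of an edge between $Y$ and $X$.
\end{proof}

\section{Clocks, chains and gadgets}
\label{s:gadgets}

Throughout the rest of the paper, $k\geq 11000$ is fixed and
\[
  \lambda=\lfloor k/1000\rfloor,\qquad W=k-479\lambda-10,\qquad
  K=W+480\lambda-1,\qquad N=500\lambda .
\]
Note that $\lambda\geq 11$, $W\geq 520\lambda$ and
$k\leq K=k+\lambda-11<1100\lambda$.

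An instance of \textsc{Bin Packing} consists of positive integers
$a_1,\dots,a_r,m,L$.  A \emph{packing} is an assignment of the items
$1,\dots,r$ to $m$ bins such that the sizes $a_i$ in each bin sum to at
most $L$.  Deciding whether a packing exists is NP-complete even when
all numbers are written in unary~\cite{GJ}.  We fix an instance and set
\[
  q=2r+1,\qquad n=m(qL+1)+1 .
\]
We now define a graph $H$, the \emph{template}.  Its vertex set is
partitioned into \emph{blocks} of two kinds.

The \emph{clock blocks} $C_1,C_2,\dots$ form a sequence.  It starts with
$4K+4$ \emph{padding} blocks, continues with blocks named
\[
  I,\ T_1,\ D_1^1,\ D_1^2,\ T_2,\ D_2^1,\ D_2^2,\ \dots,\
  T_{n-1},\ D_{n-1}^1,\ D_{n-1}^2,\ T_n,
\]
and ends with $4K+4$ more padding blocks.  The block $T_t$ is a
\emph{wall} if $t\equiv 1 \pmod{qL+1}$, and a \emph{slot} otherwise.  So
there are $m+1$ walls, including $T_1$ and $T_n$.  The $qL$ slots
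between two consecutive walls form a \emph{window}.

The \emph{job blocks} form $r$ sequences called \emph{chains}.  The
$i$th chain has $qa_i$ blocks.  A job block is \emph{odd} or
\emph{even} according to its position in its chain, and it is
\emph{internal} if it is neither the first nor the last.

The template has the following pairwise non-adjacent \emph{control
  vertices}: a vertex $c_s$ in each clock block $C_s$, a vertex $w_0$
in $I$, a vertex $w_t$ in each $T_t$, and a vertex $f_J$ in each job
block $J$.  Its other vertices come from the gadgets below.  Each gadget
has a \emph{weight}, and has only the edges that we list.

\begin{itemize}
\item The \emph{order gadget} has weight $240\lambda$.  It has a vertex
  $v_s$ in each clock block $C_s$, and $v_s$ is adjacent to $c_{s'}$ if
  and only if $s'\geq s$.

\item The \emph{frame gadget} has weight $120\lambda$.  It has a vertex
  $z$ in $I$, a vertex $z'$ in $T_n$, and a vertex $e_J$ in each job
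  block $J$.  The vertex $z$ is adjacent to $w_1$.  The vertex $z$ and
  all the vertices $e_J$ are adjacent to all the vertices $f_{J'}$.  The
  vertex $z'$ has no neighbor.

\item There are four \emph{clique gadgets}.  Each is a clique with one
  vertex in $I$ and one vertex in each block of some family.  The four
  families are the odd job blocks (weight $4\lambda$), the even job
  blocks (weight $4\lambda$), the blocks $T_1,\dots,T_n$ (weight
  $16\lambda$) and the walls (weight $7\lambda$).

\item The \emph{link gadget} has weight $\lambda$.  It has an isolated
  vertex in $I$.  For every two consecutive blocks of a chain, it has an
  edge with one end in each block.  These edges are pairwise disjoint,
  and the two ends of such an edge are \emph{mates}.

\item There are two \emph{relay gadgets} $R_1$ and $R_2$, each of weight
  $16\lambda$.  The vertices of $R_j$ are:
  \begin{itemize}
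  \item $p_0$ and $p_1$ in $I$, and $p_{t+1}$ in $D_t^j$ for
    $1\leq t<n$;
  \item $d_t^h$ and $g_t^h$ in $D_t^h$, for $1\leq t<n$ and
    $1\leq h\leq j$;
  \item $y_J$ in each job block $J$.
  \end{itemize}
  The vertices $p_t$ and $g_t^h$ are adjacent to $w_s$ if and only if
  $s\neq t$.  The vertex $d_t^h$ is adjacent to $w_s$ if and only if
  $s\geq t$.  The vertex $y_J$ is adjacent to every $w_s$.
\end{itemize}

The template contains as many disjoint copies of each gadget as its
weight.  We call these copies \emph{strands}.  All strands use the same
control vertices, and there are no edges between distinct strands.  When
we work inside one strand, we use for its vertices the names given
above.

There are $424\lambda\leq W$ strands, of which $32\lambda$ are relay
strands and $392\lambda$ are not.  We give the strands distinct
\emph{colors} from $\{1,\dots,W\}$, and each vertex of a strand has the
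color of that strand.  Control vertices have no color.  The largest
block is $I$, which has $456\lambda+2$ vertices.

\section{Timetables}
\label{s:time}

The \emph{timetable} of the instance is the graph $G$ obtained from $H$
as follows.

\begin{enumerate}
\item For each block $B$, create a set $\Gamma_B$ of $N$ new vertices,
  the \emph{core} of $B$.
\item Replace each vertex $v$ of each block $B$ by $2^N$ \emph{clones},
  one for each subset of $\Gamma_B$.  The neighborhood of a clone in
  $\Gamma_B$ is the corresponding subset.  A clone of $u$ and a clone of
  $v$ are adjacent if and only if $uv\in E(H)$.  A clone of $v$ has the
  color of $v$, if $v$ has one.
\item For each block $B$ and each $x\in\{1,\dots,W\}$, create a
  \emph{ballast vertex} $b_{B,x}$ of color $x$.  It is adjacent to all
  vertices of $\Gamma_B$, to all clones of color $x$, and to all ballast
  vertices whose color is not $x$.
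\end{enumerate}

There are no other edges.  Since $k$ is fixed, each block gives rise to
a bounded number of vertices.  So $G$ can be computed in polynomial time
from the instance written in unary.

\begin{theorem}
  \label{th:time}
  If the instance has a packing, then $\cw(G)\leq k$.  Otherwise,
  $\cw(G)>K$.
\end{theorem}

Theorem~\ref{th:main} follows, because $K+1=k+\lambda-10>k$ and a
$k$-expression of polynomial size certifies that $\cw(G)\leq k$.

\section{Outline of the proof}
\label{s:outline}

The ballast occupies $W$ labels as soon as a set contains many blocks
and misses many blocks.  A single block is easy to build on its own.
However, the labels left free by the ballast are too few to hold a large
part of a core and wait for its clones.  So each block essentially
enters a large set all at once.  The order gadget then forces every
expression to have a trunk, to which the clock blocks are added one at a
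time and in order.  The frame gadget forces the job blocks to be added
after $I$ and before $T_n$.

The relay gadgets decide when a job block $J$ may be added.  Each of
their strands normally occupies two labels.  The vertex $y_J$ needs a
third one, because it cannot share the label of the latest vertex $p_t$.
If $w_t$ has not yet been added, then $w_t$ must later tell them apart.
If $w_t$ is already in the trunk, then joining it to $y_J$ would also
join it to $p_t$.  There is one way out: to build $J$ and $T_t$ together
on the side, with the edge $y_Jw_t$, and to add them in the same union.

One could instead try to free a label by merging $p_t$ with $p_{t-1}$
once $w_t$ is in the trunk.  The vertices $d_t^h$ and $g_t^h$ make this
too expensive at the next clock block.  The two relay gadgets are
renewed at different times, so that many labels are never free at once.

Every job block is therefore added together with some $T_t$.  The clique
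and link gadgets ensure that a slot takes at most one internal job block
and that no chain runs across a wall.  The windows then play the role of
the bins.

\section{From packings to expressions}
\label{s:upper}

In this section, we assume that a packing exists, and we prove that
$\cw(G)\leq k$.

We add the clock blocks in order, one at each \emph{step}.  The chains
of the $j$th bin have at most $qL$ blocks in total.  We add them in the
$j$th window, chain after chain and block after block, each job block
together with one slot.  At a given step, let $Y$ be the set of vertices
of $H$ added earlier and let $X$ be the set of those being added.

\begin{lemma}
  \label{l:partitions}
  For each step, there is a partition of $Y\cup X$ that is valid for
  $(Y,X)$ in $H$ and has at most $479\lambda+6$ classes.  Each class
  consists of control vertices only or lies in one strand, and each
  class is contained in a class of the next step.
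\end{lemma}

\begin{proof}
  All sets below are understood to be intersected with $Y\cup X$, and
  empty classes are ignored.

  The control vertices form six classes.  The vertices $c_s$ form one
  class in $Y$ and one in $X$, and so do the vertices $f_J$.  The vertex
  $w_t$ of largest index in $Y\cup X$ forms a class, and the earlier
  vertices $w_s$ form another.  Every edge of $H$ has an end in a
  strand, so we check validity strand by strand.

  An order strand forms one class.  When $C_s$ is added, the edges of
  this strand between $Y$ and $X$ are all incident with $c_s$, which is
  complete to the class.

  A frame strand forms one class.  When $T_1$ is added, this class is
  $\{z\}$, which is complete to $\{w_1\}$.  When a job block is added,
  the class does not yet contain $z'$, so it is complete to both classes
  of vertices $f_J$.  At the other steps, the strand has no edge between
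  $Y$ and $X$.

  A clique strand forms one class in $Y$ and one in $X$.  They are
  complete to each other.

  In a link strand, each vertex whose mate is not in the same one of the
  sets $Y,X$ forms a class by itself.  The remaining vertices, including
  the isolated one, form one class.  An edge between $Y$ and $X$ joins
  two of these singletons.  There are at most three singletons, and
  there are none when a wall is added.

  Consider a strand of $R_j$.  For $1\leq t\leq n$, let $Q_t$ consist of
  $p_t$, the vertices $g_t^h$, and the vertex $y_J$ if a job block $J$
  is added with $T_t$.  The set $Q_t$ is a class from the step that adds
  $p_t$ up to and including the step that adds $D_t^j$ (up to the last
  step if $t=n$).  All other vertices of the strand form one class $Z$.
  So the strand has three classes when $D_t^j$ is added, and at most two
  otherwise.  It has edges between $Y$ and $X$ only in the following two
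  cases.
  \begin{itemize}
  \item The step adds $T_t$.  Then $Z$ consists of vertices $y_J$ and of
    vertices $p_s,g_s^h,d_s^h$ with $s<t$.  So $w_t$ is complete to $Z$.
    There is no edge between $Y$ and $X$ that joins $Q_t$ to $w_t$,
    because $Q_t\cap Y=\{p_t\}$.  The remaining edges join the new
    vertex $y_J$ to $\{w_s: s<t\}$, and $Q_t$ is complete to that class.
  \item The step adds $D_t^h$ with $h\leq j$.  The only neighbor of
    $d_t^h$ in $Y$ is $w_t$.  It is complete to $Z$, because $Q_t$ is
    still a separate class.  The neighbors of $g_t^h$ in $Y$ form the
    class $\{w_s:s<t\}$, which is complete to $Q_t$.  If $h=j$, then
    $Q_{t+1}=\{p_{t+1}\}$ is complete to both classes of vertices $w_s$.
  \end{itemize}

  So the partition is valid, and by construction its classes only grow
  and merge from one step to the next.  It remains to count them.  Set
  aside the six classes of control vertices, and one class for each of
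  the $392\lambda$ strands that are not relay strands.  The number of
  remaining classes is at most:
  \begin{itemize}
  \item $64\lambda+16\lambda+4\lambda+3\lambda=87\lambda$ when a slot is
    added (relays, two clique gadgets, link);
  \item $64\lambda+16\lambda+7\lambda=87\lambda$ when a wall is added
    (relays, two clique gadgets);
  \item $80\lambda+\lambda$ when some $D_t^h$ is added (relays, link);
  \item $64\lambda$ at the other steps.
  \end{itemize}
  The total is at most $6+392\lambda+87\lambda$.
\end{proof}

We now build $G$.  We first explain how to build the core and the clones
of a block $B$.  Create the $N$ core vertices with distinct labels, and
reserve one label for each vertex of $B$.  Add the clones one at a time:
create a clone with a spare label, join it to its neighbors in the core,
and give it the label reserved for the vertex that it replaces.  Then
merge the labels of the core, and perform the joins that correspond to
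the edges of $H[B]$.  This uses at most $N+456\lambda+3\leq k$ labels.
If a step adds two blocks, we build them so that their final labels are
distinct, take their union, and perform the joins that correspond to the
edges of $H$ between them.  This is possible since
$2(456\lambda+3)\leq k$.

Suppose that the cores, clones and ballast vertices of all blocks of $Y$
have been built.  In the partition given by Lemma~\ref{l:partitions},
replace every vertex by its clones.  Add $W$ classes for the ballast
vertices built so far, one for each color.  Add one class for all cores
built so far, and one class for each of the at most two new cores.  This
gives at most $W+479\lambda+9=k-1$ classes.

Apart from the edges that come from $H$, the only edges between the old
and the new vertices join a ballast vertex to a clone of the same color.
So the partition is valid, and we add the new cores and clones by
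Lemma~\ref{l:valid}.  We then add the ballast vertices of the new blocks
one at a time.  Each is created with the spare label, joined to its
neighbors (which form a union of classes), and merged into the ballast
class of its color.  Finally, we merge the classes of the cores.  After
the last step, we have a $k$-expression for $G$.

\section{Balanced operands and the trunk}
\label{s:trunk}

In this section and the next, we fix a $K$-expression for $G$.  Our goal
is to find a packing.

The core of a clock block is a \emph{clock core}.  An operand $S$ is
\emph{balanced} if at least $K+2$ clock cores meet $S$ and at least
$K+2$ clock cores meet $V(G)\sm S$.

\begin{lemma}
  \label{l:ballast}
  Let $(Y,X)$ be a union with $Y$ balanced.  At this union, there are
  $W$ labels that are used by ballast vertices of $Y$ and by no colored
  clone.  Moreover, clones of different colors have different labels.
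  In particular, the colored clones use fewer than $480\lambda$ labels.
\end{lemma}

\begin{proof}
  We claim that both $Y$ and $V(G)\sm Y$ contain a ballast vertex of
  each color $x$.  If $Y$ contains none, choose $K+1$ vertices of $Y$ in
  distinct cores.  The one chosen in $\Gamma_B$ is the only one of them
  that is adjacent to $b_{B,x}\notin Y$.  So they have distinct labels,
  a contradiction.  If $V(G)\sm Y$ contains none, choose $K+1$ blocks
  $B$ whose core meets $V(G)\sm Y$.  The vertices $b_{B,x}$ of these
  blocks lie in $Y$ and have distinct neighborhoods outside $Y$, again a
  contradiction.  This proves the claim.

  For each color $x$, choose ballast vertices $b_x\in Y$ and
  $b'_x\notin Y$ of color $x$.  If $x\neq y$, then $b'_y$ separates
  $b_x$ from $b_y$.  If $v$ is a clone of color $y$, then for any color
  $x'\notin\{x,y\}$, the vertex $b'_{x'}$ separates $b_x$ from $v$.
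  Finally, a clone of color $y$ is separated from every clone of another
  color, by $b'_y$ if it lies in $Y$ and by $b_y$ if it lies in $X$.  We
  conclude by Lemma~\ref{l:sep}, since $K-W<480\lambda$.
\end{proof}

A block $B$ is \emph{inside} a set $S$ if, for every vertex $v$ of $B$,
at least half of the clones of $v$ belong to $S$.  It is \emph{outside}
$S$ if, for every vertex $v$ of $B$, fewer than half of them do.

\begin{lemma}
  \label{l:atomic}
  Let $S$ be a balanced operand.
  \begin{enumerate}
  \item Every block is inside or outside $S$.
  \item If $B$ is inside $S$, then $\Gamma_B$ meets $S$.  If $B$ is
    outside $S$, then $\Gamma_B$ meets $V(G)\sm S$.
  \item At least two clock blocks are inside $S$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  We consider the labels at the union of which $S$ is an operand.  Let
  $B$ be a block and let $j=|\Gamma_B\sm S|$.  The clones in $S$ of a
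  vertex of $B$ have at most $K$ distinct neighborhoods in
  $\Gamma_B\sm S$.  So,
  \begin{equation}
    \label{e:clones}
    \text{every vertex of $B$ has at most $K2^{N-j}$ clones in $S$.}
  \end{equation}

  Suppose that $B$ is not inside $S$.  Then some vertex $v$ of $B$ has
  more than half of its clones in $V(G)\sm S$.  For any two vertices of
  $\Gamma_B$, exactly half of the clones of $v$ are adjacent to exactly
  one of them.  So the vertices of $\Gamma_B\cap S$ have distinct
  labels.  Each of them has both a neighbor and a non-neighbor among the
  clones of $v$ in $V(G)\sm S$, while a ballast vertex is adjacent to
  all clones of $v$ or to none.  Their labels therefore differ from
  those of the ballast vertices of $S$.  By Lemma~\ref{l:ballast},
  $|\Gamma_B\cap S|\leq K-W<480\lambda$, so $j>20\lambda$.  Since
  $2^{20\lambda}>2K$, it follows from~\eqref{e:clones} that $B$ is
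  outside $S$.  This proves the first item and the second half of the
  second item.  If $\Gamma_B$ does not meet $S$, then $j=N$, and $B$ is
  outside $S$ by~\eqref{e:clones}.  This completes the second item.

  For each block $B$ that is outside $S$ and whose core meets $S$,
  choose a vertex in $\Gamma_B\cap S$.  It is adjacent to a clone from
  $B$ that is not in $S$, and this clone has no neighbor in any other
  core.  So the chosen vertices have distinct labels, and there are at
  most $K$ such blocks.  Since at least $K+2$ clock cores meet $S$, the
  third item follows.
\end{proof}

\begin{lemma}
  \label{l:oneSide}
  No union has two balanced operands.
\end{lemma}

\begin{proof}
  Suppose that $Y$ and $X$ are both balanced.  Let $C_s$ be the first
  clock block that is inside one of them, say inside $Y$.  By
  Lemma~\ref{l:atomic}, two clock blocks $C_t$ and $C_{t'}$ with
  $s\leq t<t'$ are inside $X$.  In each order strand, choose a clone of
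  $v_s$ in $Y$ and a clone of $v_{t'}$ in $X$.  A clone of $c_t$ in $X$
  separates the former from the latter.  So each of the $240\lambda$
  colors of the order strands uses at least two labels, a contradiction
  to Lemma~\ref{l:ballast}.
\end{proof}

\begin{lemma}
  \label{l:trunk}
  There are balanced operands $Y_0\subset Y_1\subset\dots\subset Y_\ell$
  with $\ell\geq 1$ such that:
  \begin{enumerate}
  \item for $1\leq i\leq \ell$, $(Y_{i-1},Y_i\sm Y_{i-1})$ is a union of
    the expression;
  \item at most $2K+2$ clock blocks are inside $Y_0$, and at most $2K+2$
    are outside $Y_\ell$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $Y_0$ be a minimal vertex set of a subexpression that meets at
  least $K+2$ clock cores.  It is the union of two operands that meet at
  most $K+1$ clock cores each, so it meets at most $2K+2$.  There are
  more than $8K+8$ clock blocks, so $Y_0$ is a balanced operand.

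  Starting from $Y_0$, follow the successive unions towards the root of
  the expression for as long as the resulting set is a balanced operand.
  Let $Y_\ell$ be the last set obtained, and let $(Y_\ell,X)$ be the
  next union.  Then $V(G)\sm(Y_\ell\cup X)$ meets at most $K+1$ clock
  cores.  By Lemma~\ref{l:oneSide}, $X$ is not balanced.  Its complement
  contains $Y_\ell$, so $X$ meets at most $K+1$ clock cores.  Hence
  $V(G)\sm Y_\ell$ meets at most $2K+2$ clock cores.  The second item
  now follows from Lemma~\ref{l:atomic}, and it implies that
  $\ell\geq 1$.
\end{proof}

\section{From expressions to packings}
\label{s:lower}

We keep the notation of Lemma~\ref{l:trunk}.  The \emph{time}
$\theta(B)$ of a block $B$ is the least $i$ such that $B$ is inside
$Y_i$, and is $\infty$ if there is no such $i$.  By
Lemma~\ref{l:atomic}, we can choose for each vertex of $B$ a clone that
lies
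\begin{itemize}
\item in $Y_0$ if $\theta(B)=0$;
\item in $Y_i\sm Y_{i-1}$ if $\theta(B)=i$ with $1\leq i\leq \ell$;
\item in $V(G)\sm Y_\ell$ if $\theta(B)=\infty$.
\end{itemize}
The chosen clones induce a copy of $H$.  From here on, we identify $H$
with this copy and ignore all other vertices of $G$.

For $1\leq i\leq\ell$, \emph{step $i$} is the union
$(Y_{i-1},Y_i\sm Y_{i-1})$.  When we consider step $i$, we write $Y$ for
the union of the blocks of time less than $i$, and $X$ for the union of
the blocks of time $i$.  We say that the step \emph{adds} the blocks of
$X$.  By Lemma~\ref{l:ballast}, at every step,
\begin{equation}
  \label{e:budget}
  \begin{array}{c}
    \text{distinct strands use disjoint sets of labels, and}\\
    \text{all strands together use fewer than $480\lambda$ labels.}
  \end{array}
\end{equation}
We use Lemma~\ref{l:sep} without further mention.

\begin{lemma}
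  \label{l:clock}
  Each step adds at most one clock block.  Each clock block that is not
  a padding block is added by some step, and these blocks are added in
  their order.
\end{lemma}

\begin{proof}
  Consider a step.  By~\eqref{e:budget}, some order strand uses only one
  label.  Let $C_\alpha$ and $C_\beta$ be the first and last clock blocks
  in $Y\cup X$.  For $\alpha\leq s<\beta$, the vertex $c_s$ is adjacent
  to $v_\alpha$ and not to $v_\beta$, so it lies in the same operand as
  $v_\alpha$.  Hence $C_\alpha,\dots,C_{\beta-1}$ are all in $Y$ or all
  in $X$.  By Lemma~\ref{l:atomic}, $Y$ contains at least two clock
  blocks, so they are all in $Y$.

  It follows that the clock blocks of time $0$ form an interval
  $C_\alpha,\dots,C_{\beta_0}$, and that each step extends the current
  interval by at most one block, on the right.  By Lemma~\ref{l:trunk},
  $\alpha\leq 2K+3$ and $\beta_0\leq \alpha+2K+1\leq 4K+4$.  So the
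  initial interval contains only padding blocks.  At most $2K+2$ clock
  blocks have infinite time, so the final interval reaches the padding
  blocks at the other end.
\end{proof}

\begin{lemma}
  \label{l:frame}
  Every job block $J$ satisfies $\theta(I)<\theta(J)<\theta(T_n)$.
\end{lemma}

\begin{proof}
  If $\theta(J)\leq\theta(I)$, then at the step that adds $I$, the vertex
  $w_1$ separates $z$ from $e_J$.  If $\theta(J)\geq\theta(T_n)$, then at
  the step that adds $T_n$, the vertex $f_J$ separates $z$ from $z'$.  In
  both cases, the frame strands use at least $240\lambda$ labels at that
  step.  So do the order strands, a contradiction to~\eqref{e:budget}.
\end{proof}

From now on, we only consider steps $i$ with
$\theta(I)<i\leq\theta(T_n)$.  At such a step, every strand has a vertex
in $I\subseteq Y$, so it uses at least one label.  The \emph{load} of
the step is the number of labels used by all strands, minus
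$392\lambda$.  By~\eqref{e:budget},
\begin{equation}
  \label{e:load}
  \text{the load of every step is less than $88\lambda$.}
\end{equation}
A vertex of a link strand is \emph{loose} if it lies in one of $Y,X$ and
has a mate that does not lie in that same set.  The load is at least the
sum of the following three quantities.
\begin{itemize}
\item The number of labels used by the relay strands.
\item The total weight of the clique gadgets such that the step adds a
  block of their family.  Indeed, in each of their strands, a vertex of
  $X$ is adjacent to the vertex in $I$, so the two have different labels.
\item The number of loose vertices in all link strands.  Indeed, a loose
  vertex is separated by its mate from every other vertex of its strand,
  including the one in $I$.
\end{itemize}

At a given step, the \emph{index} of a relay strand is the largest $t$
such that $p_t\in Y$.  Note that $t\geq 1$, and that $p_{t-1}$ and
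$w_{t-1}$ are in $Y$ by Lemma~\ref{l:clock}.  The strand is
\emph{merged} if $p_{t-1}$ and $p_t$ have the same label.  This requires
$w_t\in Y$, for otherwise $w_t$ separates $p_{t-1}$ from $p_t$.

\begin{lemma}
  \label{l:merged}
  At every step, fewer than $8\lambda$ relay strands are merged.
\end{lemma}

\begin{proof}
  Suppose that a strand of $R_j$, of index $t$, is merged at step $i$.
  Then $T_t\subseteq Y$, so $t<n$.  The block $D_t^j$ is not in $Y$,
  since it contains $p_{t+1}$.  So the first step $i'\geq i$ that adds a
  clock block adds $D_t^h$ for some $h\leq j$.  The indices of the relay
  strands are the same at steps $i$ and $i'$, and merged strands stay
  merged.  It is therefore enough to bound the number $\sigma$ of strands
  that are merged at step $i'$.

  We now work at step $i'$.  A strand that is not merged uses at least
  two labels on $Y$.  A merged strand has index $t$ and belongs to some
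  $R_{j'}$ with $j'\geq h$, so it has vertices $d_t^h$ and $g_t^h$ in
  $X$.  The vertex $w_t\in Y$ separates $d_t^h$ from $p_t$ and from
  $g_t^h$.  The vertex $w_{t-1}\in Y$ separates $g_t^h$ from $p_{t-1}$,
  which has the label of $p_t$.  So $p_t$, $d_t^h$ and $g_t^h$ have three
  distinct labels.

  Each strand of $R_h$ uses one more label, on $p_{t+1}\in X$.  Indeed,
  $w_{t+1}$ separates each of $p_{t-1}$, $p_t$, $d_t^h$ and $g_t^h$ from
  $p_{t+1}$.  The load is thus at least
  $2\cdot 32\lambda+\sigma+16\lambda=80\lambda+\sigma$.
  By~\eqref{e:load}, $\sigma<8\lambda$.
\end{proof}

\begin{lemma}
  \label{l:together}
  A step that adds a job block also adds one of $T_1,\dots,T_n$.
\end{lemma}

\begin{proof}
  Suppose that a step adds a job block $J$ and none of $T_1,\dots,T_n$.
  Consider a relay strand of index $t$.  Neither $w_{t-1}$ nor $w_t$ is
  in $X$, so they separate $y_J$ from $p_{t-1}$ and from $p_t$
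  respectively.  Hence the strand uses at least three labels if it is
  not merged, and at least two if it is.  By Lemma~\ref{l:merged}, the
  load is more than $3\cdot 32\lambda-8\lambda=88\lambda$, a
  contradiction to~\eqref{e:load}.
\end{proof}

\begin{lemma}
  \label{l:slots}
  A step that adds a slot adds at most one internal job block.  A step
  that adds a wall adds no job block, and at that step every chain is
  either contained in $Y$ or disjoint from $Y$.
\end{lemma}

\begin{proof}
  Suppose that the step adds $T_t$.  Every relay strand has index $t$
  and is not merged, because $w_t\in X$.  So the relay strands contribute
  at least $64\lambda$ to the load.  The clique gadget of the family
  $T_1,\dots,T_n$ contributes $16\lambda$.  By~\eqref{e:load}, the other
  contributions sum to less than $8\lambda$.

  Hence the step does not add both an odd and an even job block.  In
  particular, it does not add two consecutive blocks of a chain.  So each
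  internal block that it adds has two loose vertices in each link strand.
  Two internal blocks would contribute $4\lambda$ through the link gadget
  and $4\lambda$ through a clique gadget, which is too much.

  If $T_t$ is a wall, then the clique gadget of the walls contributes
  $7\lambda$, and less than $\lambda$ remains.  So no job block is added.
  All link strands have the same number of loose vertices, so there are
  none.  Therefore no two consecutive blocks of a chain are such that
  exactly one of them is in $Y$.
\end{proof}

We can now finish the proof of Theorem~\ref{th:time}.  By
Lemmas~\ref{l:frame}, \ref{l:together} and~\ref{l:slots}, every job block
is added together with a slot, and all blocks of a chain are added with
slots of the same window.  Put item $i$ in the bin that corresponds to
the window of the $i$th chain.  Let $A$ be the set of items in some bin.
The $i$th chain has $qa_i-2$ internal blocks and a window has $qL$
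slots.  By Lemma~\ref{l:slots},
\[
  \sum_{i\in A}(qa_i-2)\leq qL,
  \qquad\text{so}\qquad
  \sum_{i\in A}a_i\leq L+\frac{2r}{q}<L+1 .
\]
We have found a packing.  So $\cw(G)>K$ when no packing exists, as
claimed.

\section{Applications}
\label{s:app}

\subsection*{Graphs of bounded rankwidth}

The algorithm of~\cite{EGW} for graphs of bounded treewidth does not
extend to graphs of bounded rankwidth.

\begin{corollary}
  Let $k\geq 11000$.  Unless P${}={}$NP, no polynomial time algorithm
  decides whether $\cw(G)\leq k$ for graphs $G$ of rankwidth at most $k$.
\end{corollary}

\begin{proof}
  One can test in polynomial time whether $\rw(G)\leq k$~\cite{COum}.  If
  not, then $\cw(G)>k$~\cite{OS}.  So such an algorithm would solve the
  problem of Theorem~\ref{th:main} on all graphs.
\end{proof}

\subsection*{Approximation}

When $k\geq 22000$, we have $k+\lfloor k/1000\rfloor-10>1.0005\,k$.  So
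Theorem~\ref{th:main} rules out an approximation scheme, even with a
generous running time.

\begin{corollary}
  Unless P${}={}$NP, there is no function $f$ such that cliquewidth can
  be approximated within a factor $1.0005$ in time
  $O(|V(G)|^{f(\cw(G))})$.
\end{corollary}

\subsection*{Definability}

We write CMSO for monadic second-order logic on graphs, with
quantification over vertices and sets of vertices, and with predicates
for the size of a set modulo fixed integers.  We need the following form
of the Feferman--Vaught theorem, see~\cite[Chapter~5]{CE}.  Let $\Lambda$
be a finite set and let $\rho\subseteq\Lambda^2$.  For graphs $F,F'$
whose vertices are labeled by elements of $\Lambda$, let $F\otimes F'$ be
obtained from their disjoint union by adding the edges $uv$ such that
$u\in V(F)$, $v\in V(F')$ and the pair of their labels is in $\rho$.
Then for every CMSO sentence $\varphi$, there is an equivalence relation
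with finitely many classes on labeled graphs such that the truth of
$\varphi$ in $F\otimes F'$ depends only on the classes of $F$ and $F'$.

\begin{theorem}
  For every $k\geq 11000$, no CMSO sentence defines the class of graphs
  of cliquewidth at most $k$.
\end{theorem}

\begin{proof}
  Let $G(a,L)$ be the timetable of the instance with one item of size $a$
  and one bin of capacity $L$.  By Theorem~\ref{th:time},
  $\cw(G(a,L))\leq k$ if and only if $a\leq L$.  The cores, clones and
  ballast vertices of the clock blocks induce a graph $F_L$ that depends
  only on $L$.  Those of the job blocks induce a graph $F'_a$ that depends
  only on $a$.

  Label each vertex with its kind (core, clone or ballast) and its color,
  if it has one.  Record also whether it is a clone of some $w_t$, of some
  $f_J$, or of the vertex $z$ of a frame strand.  The edges between $F_L$
  and $F'_a$ are the edges incident with ballast vertices, those that come
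  from the edges $y_Jw_t$ and $f_Jz$ of $H$, and those that come from the
  clique gadgets of the odd and even job blocks.  All are determined by
  the labels.  So $G(a,L)=F_L\otimes F'_a$ for some $\Lambda$ and $\rho$
  that do not depend on $a$ and $L$.

  Given a sentence $\varphi$, choose $L<L'$ such that $F_L$ and $F_{L'}$
  are equivalent.  Then $\varphi$ has the same truth value in $G(L',L)$
  and in $G(L',L')$.  Only the second of these graphs has cliquewidth at
  most $k$.
\end{proof}

\section{Open questions}
\label{s:open}

What is the least $k$ for which recognizing graphs of cliquewidth at most
$k$ is NP-complete?  Our weights are wasteful, but the construction needs
several scales of weights, and we do not expect it to reach $k=4$.

The saving in the relay gadget occurs when a job block and a clock block
are combined before they are added to the trunk.  This is impossible in a
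linear expression, where vertices are added one at a time.  Can graphs of
linear cliquewidth at most $k$ be recognized in polynomial time for every
fixed $k$?

Finally, rankwidth yields an approximation of cliquewidth with an
exponential error, while we only exclude a factor close to~$1$.  Is there
a constant $c$ such that, for every fixed $k$, a polynomial time algorithm
distinguishes graphs of cliquewidth at most $k$ from graphs of cliquewidth
more than $ck$?

\end{document}
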